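\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\cS{{\cal S}}
\def\cC{{\cal C}}
\def\cE{{\cal E}}
\def\cH{{\cal H}}
\def\cJ{{\cal J}}
\def\sgn{{\rm sgn}\,}
\def\diam{{\rm diam}\,}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Def}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\def\prend{\hfill$\blacksquare$\medskip}

\begin{document}
\pagestyle{myheadings}
\markboth{Functional measures for Wightman fields}{Functional measures for Wightman fields}

\title{Representation of Wightman fields by functional measures, with a non-Gaussian example in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent{\bf Abstract.} We prove that the Schwinger functions of every scalar Wightman field with a mass gap, polynomial energy bounds and time reflection symmetry are, at non-coinciding points, the moments of a Euclidean invariant probability measure. The measure is of L\'evy type and describes an ideal gas of molecules. An example shows that the mass gap cannot be dropped. Under a summability condition on the truncated functions, which allows a non-integrable two-point function, we construct a second representing measure that is reflection positive on all observables of a half-space. In $d=4$ dimensions this gives a Euclidean invariant, reflection positive, mixing probability measure whose Wightman field is not a generalized free field. That field is the Wick square of the free field, so it has no scattering.

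\vspace{.2cm}
\noindent{\bf Key words}: {\em Nelson--Symanzik positivity, reflection positivity, truncated Schwinger functions, L\'evy fields, Wick ordering.}

\vspace{.2cm}
\noindent{\bf MSC (2020)}: \underline{81T08}, 81T05, 60G20, 60G55

\tableofcontents
}

\section{Introduction}
\label{1sec}
Suppose we want real random variables $X_1,\ldots,X_n$ with $\langle X_1\cdots X_n\rangle=c$, such that every product of fewer distinct $X_j$ has mean zero. This is possible for every real $c$. One draws $n$ signs uniformly among those whose product is the sign of $c$, and multiplies them by $|c|^{1/n}$. Positivity only forces moments like $\langle X_j^2\rangle$ to be large, and these were left free. Euclidean quantum field theory is in a similar position. A Wightman field determines its Schwinger functions at pairwise different points, and prescribes nothing where points coincide.

Constructive field theory leads from a probability measure on distributions to a Wightman field \cite{Ne,OS,GJ}. The converse question is as old as the method \cite{Si}: are the Schwinger functions of a given Wightman field the moments of such a measure? This property is called Nelson--Symanzik positivity. Borchers and Yngvason \cite{BY} characterized the Schwinger functions that are moments of a {\em complex} measure, and Yngvason \cite{Yn} studied Euclidean invariant representations of that kind. We know of no general result that gives a positive measure.

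A second question concerns $d=4$. The known Wightman fields there that are not generalized free fields, such as Wick polynomials, have Schwinger functions that are too singular to be integrated against test functions. The Wick square of the Euclidean free field, for instance, is a random distribution only for $d\leq3$, where it is related to the Brownian loop soup (see \cite{LJ} for reflection positivity in that setting). To our knowledge, no Euclidean invariant, reflection positive and mixing measure has been found in $d=4$ whose moments at separated points are non-Gaussian.

Measures of L\'evy type were proposed as a way out. Convoluted L\'evy noise has explicit truncated moments that continue to local relativistic Wightman functions, but with an indefinite metric \cite{AGW1,AGW2}; a recent construction from L\'evy fields relaxes the axioms in another way \cite{AKYY}. Djah, Gottschalk and Ouerdiane \cite{DGO} made the truncated moments of a general measure the building blocks of a Feynman graph calculus, with such measures as the main examples. It remained unclear whether a L\'evy field can describe a given theory with positive metric.

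In this article we start from the truncated functions and build the measure. We obtain three results.
\begin{itemize}
\item Every scalar Wightman field with a mass gap, polynomial energy bounds and real Schwinger functions is represented by a Euclidean invariant, mixing, infinitely divisible probability measure (Theorem \ref{4.1theo}). This holds in every dimension $d\geq2$.
\item Without the mass gap the statement is false (Proposition \ref{4.1prop}).
\item If the truncated functions are summable in the sense of (\ref{6.1eqa}), there is a representing measure that is itself reflection positive (Theorem \ref{7.1theo}). This yields a non-Gaussian example in $d=4$ (Corollary \ref{8.1cor}).
\end{itemize}
We do not construct any new Wightman theory. What is new is the passage from Wightman theories to measures.

The article is organized as follows. Section \ref{2sec} fixes the notation. In Section \ref{3sec} the sign trick from the first paragraph is turned into a gas of molecules, which is applied to Wightman fields in Section \ref{4sec}. The remaining sections deal with reflection positivity. Section \ref{5sec} introduces an ultralocal noise whose density changes by a bounded factor under point-like shifts. Section \ref{6sec} shows that this noise can absorb a small signed L\'evy measure. Reflection positivity is derived in Section \ref{7sec} from the Wick ordering of \cite{DGO}, and Section \ref{8sec} treats $d=4$. Two elementary estimates are proved in the appendices.

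\section{Schwinger functions and general functional measures}
\label{2sec}
Let $d\geq2$, let $\R^d_+=\{x:x^1>0\}$, and let $\theta$ be the reflection of $x^1$. We consider a sequence $S=(S_n)_{n\geq1}$ of functions of $n$ pairwise different points of $\R^d$, subject to the following conditions.
\begin{enumerate}
\item Each $S_n$ is real, continuous and symmetric. We write $S(X)$ for its value on a set $X$ of $n$ points, and put $S(\emptyset)=1$.
\item Each $S_n$ is invariant under the Euclidean group, including reflections.
\item The kernel $(X,Y)\mapsto S(\theta X\cup Y)$ on finite subsets of $\R^d_+$ is positive semidefinite.
\end{enumerate}
The truncated functions $S^T$ are defined by $S(X)=\sum\prod_lS^T(I_l)$, where the sum runs over the partitions $\{I_l\}$ of $X$.

\begin{Def}
\label{2.1def}{\rm
A probability measure $\nu$ on $\cS'=\cS'(\R^d)$ {\em represents} $S$ if its moments exist as tempered distributions and
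\begin{equation}
\label{2.1eqa}
\langle\phi(f_1)\cdots\phi(f_n)\rangle_\nu=\int S_n(x)\,f_1(x_1)\cdots f_n(x_n)\,dx
\end{equation}
for all $f_1,\ldots,f_n\in C_c^\infty(\R^d)$ with pairwise disjoint supports. It is {\em reflection positive} if $\langle\overline{F\circ\theta}\,F\rangle_\nu\geq0$ for every $F\in L^2(\nu)$ that is measurable with respect to the variables $\phi(f)$, $f\in C_c^\infty(\R^d_+)$.}
\end{Def}

In (\ref{2.1eqa}) one may equivalently use cumulants on the left and $S_n^T$ on the right. Reflection positivity of $\nu$ is stronger than condition 3, since it also involves powers like $\phi(f)^2$. We thus have two problems:
\begin{enumerate}
\item[P1.] Find a Euclidean invariant measure that represents $S$.
\item[P2.] Find such a measure that is reflection positive.
\end{enumerate}
The following facts are standard.
\begin{itemize}
\item[F1.] The Schwinger functions of a Hermitian scalar Wightman field are real analytic at non-coinciding points, symmetric, and invariant under translations and rotations. They obey $S(\theta X)=\overline{S(X)}$ and condition 3, and they determine the Wightman functions \cite{OS,Si}. So conditions 1--3 hold as soon as they are real, which means time reflection symmetry.
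\item[F2.] A continuous positive definite functional $\cC$ on real test functions with $\cC(0)=1$ is the characteristic functional of a probability measure on $\cS'$ (Minlos).
\item[F3.] Let $\pi$ be a Poisson process with intensity $M$. The joint cumulant of the sums $\sum_{\omega\in\pi}g_l(\omega)$, $l=1,\ldots,r$, is $\int g_1\cdots g_r\,dM$, provided that all powers of the $|g_l|$ are integrable. For $g\geq0$ the Mecke equation $\E\sum_{\omega\in\pi}g(\omega,\pi\setminus\omega)=\int\E\,g(\omega,\pi)\,M(d\omega)$ holds \cite{LP}.
\end{itemize}
We write $J_jf=(f,\nabla f,\ldots,\nabla^jf)$. It takes values in the space $\cJ_j$ of symmetric tensors of rank at most $j$, which carries its rotation invariant Euclidean norm.

\section{An ideal gas of molecules with given truncated functions}
\label{3sec}
In this section we use conditions 1 and 2 and one bound. For a fixed $K\in\N$ put
\[
P_n(x)=\prod_{j=2}^n\left(1+|x_j-x_{j-1}|^{-K}\right).
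\]
We assume that for every $n\geq2$ there are $C_n,c_n>0$ with
\begin{equation}
\label{3.1eqa}
|S_n^T(x)|\leq C_n\,e^{-c_n\diam x}\sum_{\pi\in{\rm Perm}(n)}P_n(x_\pi).
\end{equation}
Nothing is assumed about the dependence of $C_n$ and $c_n$ on $n$. The function
\[
s_n(x)=n!\,S_n^T(x)\,P_n(x)\Big/\sum_\pi P_n(x_\pi)
\]
is Euclidean invariant, has symmetrization $S_n^T$, and obeys $|s_n|\leq n!\,C_ne^{-c_n\diam x}P_n$.

The singularities of $s_n$ are removed by passing from point charges to multipoles. For $t_2,\ldots,t_n\in[0,1]$ let $y_j=x_j-x_{j-1}$, $z_1=x_1$ and $z_j=x_{j-1}+t_jy_j$. Define
\[
\zeta_1(f)=f(z_1),\qquad \zeta_j(f)=|y_j|^{-K}\big((y_j\cdot\nabla)^Kf\big)(z_j)\quad(j\geq2),
\]
\[
\lambda_n(dx,dt)=|s_n(x)|\prod_{j=2}^n\frac{|y_j|^K(1-t_j)^{K-1}}{(K-1)!}\,dx\,dt .
\]
The measure $\lambda_n$ is the product of $dx_1$ with a measure in $(y,t)$. By (\ref{3.1eqa}) the latter has finite mass, which we call $L_n$.

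\begin{lem}
\label{3.1lem}
If $f_1,\ldots,f_n\in C_c^\infty(\R^d)$ have pairwise disjoint supports, then
\[
\int\sgn s_n(x)\prod_{j=1}^n\zeta_j(f_j)\,d\lambda_n=\int s_n(x)\prod_{j=1}^nf_j(x_j)\,dx .
\]
\end{lem}
\noindent{\bf Proof.} By Taylor's formula, the $t$-integrations on the left give the integrand
\[
s_n(x)\,f_1(x_1)\prod_{j=2}^n\big(f_j(x_j)-T_j\big),
\]
where $T_j$ is the Taylor polynomial of $f_j$ of degree $K-1$ at $x_{j-1}$, evaluated at $x_j$. The supports are disjoint, so $f_{j-1}(x_{j-1})\,T_j=0$. Hence $T_2,T_3,\ldots,T_n$ drop out one after the other.\prend

Put $a_n=\max\{1,L_n^{2/n}\}$. A {\em molecule} of size $n\geq2$ is the distribution
\[
\omega=a_n\sum_{j=1}^n\sigma_j\zeta_j .
\]
Here $(x,t)$ has intensity $\lambda_n/(n!\,a_n^n)$. Given $(x,t)$, the signs $\sigma\in\{\pm1\}^n$ are uniform among those with $\sigma_1\cdots\sigma_n=\sgn s_n(x)$. Let $M_n$ be the resulting measure on molecules, let $\pi$ be a Poisson process with intensity $M=\sum_{n\geq2}M_n$, and set
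\begin{equation}
\label{3.2eqa}
\phi=S_1+\sum_{\omega\in\pi}\omega .
\end{equation}

\begin{theo}
\label{3.1theo}
Let $S$ fulfill conditions 1 and 2 and the bound (\ref{3.1eqa}). Then (\ref{3.2eqa}) is almost surely a tempered distribution. Its law represents $S$ and is Euclidean invariant, mixing and infinitely divisible.
\end{theo}
\noindent{\bf Proof.} We have $|\zeta_j(f)|\leq|J_Kf(z_j)|$, and $z_j-x_1$ does not depend on $x_1$. For $g\geq0$ and $r\in\N$ it follows that
\[
\int\Big(a_n\sum_jg(z_j)\Big)^rdM_n\leq\frac{n^r\,a_n^{r-n}L_n}{n!}\int_{\R^d}g^r\,dx .
\]
For $n\geq2r$ we have $a_n^{r-n}L_n\leq a_n^{-n/2}L_n\leq1$. So the right hand side is summable in $n$ for every $r$. The choice $r=1$, $g=(1+|x|)^{-d-1}$ shows that $\phi\in\cS'$ almost surely. The choice $g=|J_Kf|$ and F3 show that all moments exist and are tempered.

The construction is Euclidean covariant. It is infinitely divisible because $M$ can be divided by any integer. It is mixing because $\phi$ is a translation equivariant function of a stationary, independently marked Poisson process, namely that of the points $x_1$.

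Now let $f_1,\ldots,f_r$ have disjoint supports and expand $\prod_l\omega(f_l)$. Each $\zeta_j$ is supported at one point, so only products of $r$ distinct multipoles survive. There are none if $r>n$. If $r<n$, the average over the signs vanishes, since any proper subfamily of the $\sigma_j$ is uniformly distributed. For $r=n$, Lemma \ref{3.1lem} gives
\[
\int\prod_l\omega(f_l)\,dM_n=\frac1{n!}\sum_{\tau\in{\rm Perm}(n)}\int s_n(x)\prod_jf_{\tau(j)}(x_j)\,dx=\int S_n^T(x)\prod_jf_j(x_j)\,dx .
\]
By F3 these are the cumulants of order $n\geq2$, and the mean of $\phi$ is $S_1$.\prend

\section{Application to Wightman fields}
\label{4sec}
Let $\Phi$ be a Hermitian scalar Wightman field with vacuum $\Omega$, Hamiltonian $H$ and momentum $\vec P$. We impose:
\begin{itemize}
\item[W1.] (Mass gap) $H\geq m>0$ on the orthogonal complement of $\Omega$.
\item[W2.] (Polynomial energy bound, cf.\ \cite{FH}) The field at a point exists as a quadratic form, and $B=(1+H)^{-s}\Phi(0)(1+H)^{-s}$ is bounded for some $s$.
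\item[W3.] The Schwinger functions are real.
\end{itemize}
Condition W3 is clearly necessary for a representation by a real random field.

\begin{lem}
\label{4.1lem}
W1 and W2 imply (\ref{3.1eqa}) for any integer $K\geq\max\{1,2s\}$.
\end{lem}
\noindent{\bf Proof.} Suppose first that the times are ordered, $\tau_j=x^1_{j+1}-x^1_j>0$. Then
\[
S_n(x)=\langle\Omega,B\,U_1B\cdots U_{n-1}B\,\Omega\rangle,\qquad U_j=(1+H)^{2s}e^{-\tau_jH+i(\vec x_{j+1}-\vec x_j)\cdot\vec P}.
\]
With $E_\Omega$ the projection onto the vacuum,
\[
\|U_j\|\leq C(1+\tau_j^{-K}),\qquad\|U_j-E_\Omega\|\leq C(1+\tau_j^{-K})\,e^{-m\tau_j/2}.
\]
The same formulas hold for every subset of the points.

Let $\tau$ be the largest $\tau_j$. This gap splits the points into an earlier set $X'$ and a later set $X''$. The function $S_n^T$ is a linear combination of products $\prod_lS(I_l)$ over partitions. This combination vanishes if each $S(I)$ is replaced by $S(I\cap X')S(I\cap X'')$, and such a replacement changes one operator $U$ into $E_\Omega$. In each product, the point $x_{j+1}$ is preceded by at most one operator $U$, and the time difference in it is at least $\tau_j$. Therefore
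\[
|S_n^T(x)|\leq C_n\,e^{-m\tau/2}\prod_j(1+\tau_j^{-K}).
\]
For arbitrary distinct points we choose the time direction at random. A uniform unit vector $e$ satisfies $|e\cdot v|<\delta|v|$ with probability $O(\delta)$. So there are $\delta_n>0$ and a direction $e$ with $|e\cdot(x_i-x_j)|\geq\delta_n|x_i-x_j|$ for all $i,j$. In the corresponding order, $\tau_j\geq\delta_n|x_{j+1}-x_j|$ and $\tau\geq\delta_n\diam x/n$. Rotation invariance and symmetry give (\ref{3.1eqa}).\prend

Together with F1 and Theorem \ref{3.1theo}, this solves Problem P1.

\begin{theo}
\label{4.1theo}
Let $d\geq2$. The Schwinger functions of every Hermitian scalar Wightman field with W1--W3 are represented by a Euclidean invariant, mixing and infinitely divisible probability measure on $\cS'(\R^d)$.
\end{theo}

In particular, any interacting field with these properties, in any dimension, comes from a measure of L\'evy type. The next result shows that some decay assumption is needed.

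\begin{prop}
\label{4.1prop}
For $d\geq4$ there is a Hermitian scalar Wightman field with a unique vacuum that fulfills W2 and W3, but is not represented by any translation invariant probability measure.
\end{prop}
\noindent{\bf Proof.} Take independent free fields $\varphi_1,\ldots,\varphi_d$ with distinct masses $m_a>0$, and a massless free field $\psi$. Put
\[
\Phi=\sum_a\varphi_a+\lambda\,\psi\,\det(\partial_\mu\varphi_a),\qquad\lambda\in\R .
\]
This is a Wick polynomial, scalar under the proper Lorentz group. It obeys W2 by the usual bounds on annihilation operators; for $\psi$ these require $\int_{|\vec p|<1}|\vec p|^{-2}d\vec p<\infty$, that is $d\geq4$. Each term of the determinant has exactly one time derivative. So the Schwinger functions are obtained by Wick's rule with $\lambda$ replaced by $\pm i\lambda$. They are real, because $\psi$ must occur an even number of times.

Suppose that a translation invariant $\nu$ represents them. Let $F=\phi(f_0)\cdots\phi(f_d)$ with disjoint supports, and let $F_v$ be its translate by $v$. For large $|v|$, the covariance of $F$ and $F_v$ is the sum of the graphs that join the two groups of points. A massive line between the groups is exponentially small, and two massless lines give $O(|v|^{4-2d})$. Hence
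\begin{equation}
\label{4.1eqa}
{\rm Cov}(F,F_v)=-c\,A^2|v|^{2-d}+o(|v|^{2-d}),\qquad c>0 .
\end{equation}
Here $iA$ is the sum of the contractions within one group that leave a single $\psi$ free. It is imaginary, since it contains only odd powers of $i\lambda$.

Before smearing, the coefficient of $\lambda$ in $A$ is, up to sign,
\[
\sum_{j=0}^d\sum_\tau\det\big(\nabla C_a(x_j-x_{\tau(a)})\big)_{a=1}^d ,
\]
where $C_a=(-\Delta+m_a^2)^{-1}$ and $\tau$ runs over the bijections from $\{1,\ldots,d\}$ onto $\{0,\ldots,d\}\setminus\{j\}$. Let $x=Ry$, with $y$ the vertices of a nondegenerate simplex. As $R\to\infty$, the term $(j,\tau)$ is nonzero and decays at the exponential rate $\sum_am_a|y_j-y_{\tau(a)}|$. These rates are distinct linear forms in the edge lengths, so for generic $y$ one term dominates. Thus $A\neq0$ for suitable $f_j$ and small $\lambda\neq0$.

The covariance is bounded in $v$. By (\ref{4.1eqa}), the variance of $\int_{|v|<L}F_v\,dv$ is then asymptotic to a negative multiple of $L^{d+2}$, a contradiction.\prend

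\section{An ultralocal noise with bounded shift densities}
\label{5sec}
The measure of Theorem \ref{3.1theo} need not be reflection positive, since $|S_n^T|$ enters its moments on partial diagonals. For Problem P2 we shall add only ultralocal noise, which does not affect reflection positivity. This section provides the noise.

Let $q=2d+2$ and $k=q+d+2$. Let $r$ be the probability measure on $\cJ_q$ with density proportional to $e^{-|\zeta|}$, and let $\hat r$ be its Fourier transform. For $D\subseteq\R^d$ set
\begin{equation}
\label{5.1eqa}
\cC_D(f)=\exp\int_D\Big(-\tfrac12|J_kf|^2+\hat r(J_qf)-1\Big)\,dx .
\end{equation}
This is the characteristic functional of a Gaussian noise plus an independent Poisson gas of multipoles $\zeta_y(f)=\zeta\cdot J_qf(y)$, with intensity $dy\,r(d\zeta)$.

Fix a unit cube $Q$. Let $3Q$ and $5Q$ be the closed concentric cubes of sides 3 and 5. Let $\cH$ be the Sobolev space with norm $\|f\|^2=\int_{5Q}|J_kf|^2dx$. Choose an orthonormal basis $(e_i)$ and independent standard Gaussians $g_i$, and put
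\[
G(f)=\sum_ig_i\,(e_i,f)_\cH,\qquad u=\sum_ig_i\,e_i .
\]
The embedding $H^k(5Q)\to H^{k-j}(5Q)$ is Hilbert--Schmidt for $j>d/2$ \cite{AF}. By the Sobolev theorem, the series for $u$ therefore converges almost surely in $C^q(5Q)$.

For a finite sum $\ell$ of multipoles of order at most $q$, let $\ell^\sharp\in\cH$ be its Riesz representative and $\|\ell\|=\|\ell^\sharp\|$. Note that $\|\zeta_y\|\leq c\,|\zeta|$. Define $\cE_u(\ell)=\exp(\ell(u)-\frac12\|\ell\|^2)$. Then
\begin{equation}
\label{5.2eqa}
\E\big[e^{iG(f)}\cE_u(\ell)\big]=e^{i\ell(f)-\frac12\|f\|^2},\qquad
\cE_u(\ell+h)=\cE_u(\ell)\,\cE_{u-\ell^\sharp}(h).
\end{equation}
Let $N$ be the sum of the Poisson multipoles in $5Q$, and put
\[
p_h(u)=\E_N\,\cE_u(N+h)\in(0,\infty].
\]
Thus $p_h$ is the density of the noise, shifted by $h$, with respect to its Gaussian part. A {\em unit multipole} is a functional $f\mapsto\zeta\cdot J_1f(x)$ with $|\zeta|\leq1$ and $x\in3Q$.

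\begin{lem}
\label{5.1lem}
There is $C=C(d)$ such that $p_h(u)\leq C^n\,p_0(u)$ for every $u\in C^q(5Q)$ and every sum $h$ of $n$ unit multipoles.
\end{lem}
\noindent{\bf Proof.} By (\ref{5.2eqa}), $p_{\ell+h}(u)=\cE_u(\ell)\,p_h(u-\ell^\sharp)$. So it is enough to treat one unit multipole $h$, located at $x$, for all $u$. Write $w=u-N^\sharp$ and $[A]=\E_N[A\,\cE_u(N)]$ for $A\geq0$. Then $[1]=p_0(u)$ and
\begin{equation}
\label{5.3eqa}
p_h(u)=[\cE_w(h)]\leq\big[e^{|J_1w(x)|}\big].
\end{equation}
Let $\varrho$ be the minimum of 1 and the distance from $x$ to the Poisson points. Let $B$ be the open ball of radius $\varrho$ around $x$. If $\varrho<1$, let $y_1$ be the nearest point. We bound $w$ at $y_1$ by changing the multipole there, and in $B$ by inserting a new one.

Adding a fixed $\xi\in\cJ_q$ to the multipole at $y_1$ changes its density by a factor of at most $e^{|\xi|}$. Hence $[1_{\varrho<1}\,\cE_w(\xi_{y_1})]\leq e^{|\xi|}[1]$. Sum this over large positive and negative multiples of an orthonormal basis of $\cJ_q$. For every $\lambda>0$ we get
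\begin{equation}
\label{5.4eqa}
\big[1_{\varrho<1}\,e^{\lambda|J_qw(y_1)|}\big]\leq C_\lambda[1].
\end{equation}

Next, a Poisson point lies in the ball $B$ defined by the {\em remaining} points only if it is the point nearest to $x$. So at most one point has this property, and the Mecke equation gives
\[
\Big[\int_Bdy\int r(d\zeta)\,\cE_w(\zeta_y)\Big]\leq[1].
\]
Restrict $\zeta$ to the unit ball centered at distance $\lambda+1$ from the origin in the direction of $J_qw(y)$. There $\zeta_y(w)\geq\lambda|J_qw(y)|$ and $|\zeta|\leq\lambda+2$. Therefore
\begin{equation}
\label{5.5eqa}
\Big[\int_Be^{\lambda|J_qw(y)|}\,dy\Big]\leq C_\lambda[1].
\end{equation}

By Lemma \ref{B.1lem},
\[
|J_1w(x)|\leq C\,1_{\varrho<1}|J_qw(y_1)|+C\int_B|J_qw|\,dy .
\]
Jensen's inequality on a cube of side 2 containing $B$ gives $\exp(\int_Ba)\leq1+\int_B\exp(2^da)$. Using $e^{a+b}\leq e^{2a}+e^{2b}$ together with (\ref{5.4eqa}) and (\ref{5.5eqa}), we conclude that (\ref{5.3eqa}) is at most $C[1]$.\prend

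Since $\E\,p_0=1$, the formula $\E_Q[A]=\E[A\,p_0(u)]$ defines a probability measure. By (\ref{5.2eqa}), $\cC_{5Q}(f)=\E_Q[e^{iG(f)}]$.

\begin{lem}
\label{5.2lem}
Let $\ell$ be a sum of $n$ unit multipoles, and let $h_1,\ldots,h_{n'}$ be unit multipoles. There is a real random variable $a$, independent of $f$ and measurable in these data, such that
\[
e^{i\ell(f)}\prod_{j=1}^{n'}\big(ih_j(f)\big)\;\cC_{5Q}(f)=\E_Q\big[e^{iG(f)}a\big],\qquad|a|\leq C_1^{\,n+n'}(n')^{n'/2}.
\]
Here $C_1=C_1(d)\geq1$, $0^0=1$, and $a=1$ if $n=n'=0$.
\end{lem}
\noindent{\bf Proof.} Extend $\cE_u$ holomorphically to complex combinations of multipoles, and put
\[
a=\frac1{p_0(u)}\,\E_N\,\partial_{z_1}\cdots\partial_{z_{n'}}\cE_u\Big(N+\ell+\sum_jz_jh_j\Big)\Big|_{z=0}.
\]
For real $h,h'$ one has $|\cE_u(h+ih')|=e^{\|h'\|^2/2}\,\cE_u(h)$. Apply Cauchy's formula on the circles $|z_j|=(n')^{-1/2}$. There the imaginary part of the argument has norm at most $c\sqrt{n'}$. Its real part is $N$ plus a sum of $n+n'$ unit multipoles. Lemma \ref{5.1lem} now gives the bound. The identity follows by differentiating (\ref{5.2eqa}) and applying Fubini's theorem.\prend

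\section{Absorption of a signed L\'evy measure}
\label{6sec}
From now on we replace (\ref{3.1eqa}) by the summability condition
\begin{equation}
\label{6.1eqa}
\begin{gathered}
\int\min\{1,|x|^2\}\,|S_2^T(0,x)|\,dx<\infty,\\
\int|S_n^T(0,x_2,\ldots,x_n)|\,dx_2\cdots dx_n\leq A^n\,n!\qquad(n\geq3).
\end{gathered}
\end{equation}
Let $\tilde S_2=S_2^T\,1_{\{|x_1-x_2|>1\}}$ and $\tilde S_n=S_n^T$ for $n\neq2$. After enlarging $A$, the second bound holds for $\tilde S_n$ and all $n\geq1$. For complex $F\in\cS$ with $A\|F\|_\infty<1$, define $V[F]=V'[F]+V''[F]$ by
\[
V'[F]=\sum_{n\geq1}\frac1{n!}\int\tilde S_n\,F^{\otimes n}\,dx,
\]
\[
V''[F]=-\frac14\int_{|x-y|\leq1}S_2^T(x,y)\,\big(F(x)-F(y)\big)^2\,dx\,dy .
\]
This is the generating functional of the truncated functions, with the pair term renormalized by a multiple of $\int F^2$. Our candidate for a characteristic functional is
\begin{equation}
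\label{6.2eqa}
\cC(f)=\cC_{\R^d}(f)^{2\cdot5^d}\exp V[i\varepsilon\sin f].
\end{equation}
The source $i\varepsilon\sin f$ is a local function of $f$, and it agrees with $i\varepsilon f$ to first order. Unlike $i\varepsilon f$ it is bounded. Moreover, $i\sin f=\frac12(e^{if}-e^{-if})$ turns $V'$ into a L\'evy exponent with a signed L\'evy measure. Such exponents are studied in finite dimension in \cite{LPS}. The use of a cluster expansion to prove positivity below is in the spirit of the realizability theorems for point processes in \cite{KLS}.

\begin{prop}
\label{6.1prop}
Under conditions 1 and 2 and (\ref{6.1eqa}), $\cC$ is the characteristic functional of a probability measure on $\cS'$ for all sufficiently small $\varepsilon>0$.
\end{prop}
\noindent{\bf Proof.} The functional is normalized and continuous on $\cS$. By F2 it suffices to prove positive definiteness on $C_c^\infty(\R^d)$. Tile $\R^d$ by unit cubes $Q$. Almost every point lies in $5^d$ of the cubes $5Q$. Hence
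\begin{equation}
\label{6.3eqa}
\cC(f)=\prod_Q\Big(\cC_{5Q}(f)\,e^{V''_Q(f)}\Big)\cdot\Big(e^{V'[i\varepsilon\sin f]}\prod_Q\cC_{5Q}(f)\Big),
\end{equation}
where $V_Q''(f)$ is the part of $V''[i\varepsilon\sin f]$ with $x\in Q$. We show that each bracket is positive definite.

With $z_t=y+t(x-y)$ and $e=(x-y)/|x-y|$ we have
\[
i\sin f(x)-i\sin f(y)=|x-y|\int_0^1\frac12\sum_{\sigma=\pm1}e^{i\sigma f(z_t)}\;i\,e\cdot\nabla f(z_t)\,dt ,
\]
and $z_t\in3Q$ if $x\in Q$ and $|x-y|\leq1$. So $V_Q''$ is an integral of expressions as in Lemma \ref{5.2lem}, with $n=n'=2$, against a real measure. By (\ref{6.1eqa}) this measure has total variation at most $c\,\varepsilon^2$. Expanding the exponential, we obtain $\cC_{5Q}\,e^{V_Q''}=\E_Q[e^{iG(f)}(1+b)]$ with a real $b$ that satisfies
\[
|b|\leq\sum_{j\geq1}\frac{(c\,\varepsilon^2)^j}{j!}\,C_1^{4j}(2j)^j\leq\sum_{j\geq1}\big(2e\,c\,C_1^4\,\varepsilon^2\big)^j .
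\]
This is less than 1 for small $\varepsilon$. Thus the first brackets in (\ref{6.3eqa}) are Fourier transforms of positive measures.

For the last bracket, let $\Lambda$ be a finite set of cubes that covers the supports of the test functions under consideration. A {\em cluster} $\gamma$ is a tuple of points $x_1,\ldots,x_n$ in the cubes of $\Lambda$, with signs $\sigma_1,\ldots,\sigma_n$. Write $n=n(\gamma)$. Then
\[
V'[i\varepsilon\sin f]=\int e^{i\sum_j\sigma_jf(x_j)}\,\rho(d\gamma),\qquad
\rho(d\gamma)=\frac{\varepsilon^n}{n!}\,\tilde S_n(x)\prod_j\frac{\sigma_j}2\;dx .
\]
The clusters of size $n$ that touch a given cube have $|\rho|$-measure at most $n(A\varepsilon)^n$.

Take independent copies $(G_Q,u_Q)$ of the Gaussian data, with expectation $\E_\Lambda=\bigotimes_{Q\in\Lambda}\E_Q$. For a family $\gamma_1,\ldots,\gamma_j$, let $a_Q$ be the random variable of Lemma \ref{5.2lem} that belongs to the signed point masses of the family in $Q$, with $n'=0$. Expanding the exponential gives
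\[
e^{V'[i\varepsilon\sin f]}\prod_{Q\in\Lambda}\cC_{5Q}(f)=\E_\Lambda\Big[e^{i\sum_QG_Q(f)}\,Z(\Lambda)\Big],\qquad
Z(\Lambda)=\sum_{j\geq0}\frac1{j!}\int\prod_Qa_Q\;d\rho^{\otimes j}.
\]
Here $a_Q=1$ if $Q$ contains no point, and $|a_Q|\leq C_1^{n_Q}$ if it contains $n_Q$ points. By Lemma \ref{A.1lem}, $Z(\Lambda)>0$ almost surely as soon as $\sum_nn(4C_1A\varepsilon)^n\leq\log2$. This condition does not depend on $\Lambda$. The remaining factors $\cC_{5Q}$, $Q\notin\Lambda$, are positive definite by themselves.\prend

\section{Wick ordering and reflection positivity}
\label{7sec}
For finite sets $X,Y\subset\R^d_+$ let
\[
W(X,Y)=\sum\prod_lS^T(I_l),
\]
where the sum runs over the partitions of $\theta X\cup Y$ all of whose blocks meet both $\theta X$ and $Y$. We put $W(\emptyset,\emptyset)=1$. In the language of \cite[Section 5]{DGO}, this is the correlation of two Wick ordered monomials: self-contractions are omitted. In particular, the singular pair function only occurs across the mirror.

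\begin{lem}
\label{7.1lem}
Under conditions 1--3, the kernel $W$ is positive semidefinite.
\end{lem}
\noindent{\bf Proof.} Sort the blocks of a partition of $\theta X\cup Y$ into those contained in $\theta X$, those contained in $Y$, and the rest. This gives
\[
S(\theta X\cup Y)=\sum_{X'\subseteq X}\sum_{Y'\subseteq Y}S(X\setminus X')\,S(Y\setminus Y')\,W(X',Y').
\]
The matrix $S(X\setminus X')1_{X'\subseteq X}$ is real and triangular with unit diagonal. Its inverse $c$ is therefore real, and $W(X,Y)=\sum c(X,X')\,c(Y,Y')\,S(\theta X'\cup Y')$. Condition 3 gives the claim.\prend

We can now solve Problem P2.

\begin{theo}
\label{7.1theo}
Let $S$ fulfill conditions 1--3 and (\ref{6.1eqa}). Then $S$ is represented by a Euclidean invariant, reflection positive and mixing probability measure $\nu$ on $\cS'(\R^d)$. Moreover, there is a continuous norm $\|\cdot\|_*$ on $\cS$ such that $\langle e^{|\phi(f)|}\rangle_\nu$ is bounded on $\{\|f\|_*\leq1\}$.
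\end{theo}
\noindent{\bf Proof.} Fix $\varepsilon<1/(4A)$ as in Proposition \ref{6.1prop}, and let $\nu'$ be the measure with characteristic functional (\ref{6.2eqa}). It is Euclidean invariant because $\cC$ is. We shall take for $\nu$ the image of $\nu'$ under $\phi\mapsto\phi/\varepsilon$.

{\em Exponential moments.} Suppose $\|f\|_1+\|J_kf\|_2+\|J_qf\|_\infty\leq1$. Then $t\mapsto\cC(tf)$ is holomorphic in the disc $|t|<1/2$, and bounded there uniformly in $f$. A characteristic function with this property has uniformly bounded exponential moments of order $1/4$ \cite[Chapter 7]{Lu}. This gives the last assertion. By H\"older's inequality, the moments are tempered distributions.

{\em Representation.} The exponent in (\ref{5.1eqa}) is additive on functions with disjoint supports, and it has no linear term. If $F_1,F_2$ have disjoint compact supports, then
\begin{equation}
\label{7.1eqa}
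\begin{gathered}
V[F_1+F_2]=V[F_1]+V[F_2]+R(F_1,F_2),\\
R(F_1,F_2)=\sum_{j,l\geq1}\frac1{j!\,l!}\int S^T_{j+l}\;F_1^{\otimes j}\otimes F_2^{\otimes l}\,dx .
\end{gathered}
\end{equation}
Indeed, the cross term of $V''$ restores the part of $S_2^T$ that is missing in $\tilde S_2$. The series converges absolutely if $\|F_1\|_\infty,\|F_2\|_\infty\leq\varepsilon$.

Now let $f_1,\ldots,f_n$ have disjoint supports. Then $\sin\sum_jt_jf_j=\sum_j\sin(t_jf_j)$. So the coefficient of $t_1\cdots t_n$ in $\log\cC(\sum_jt_jf_j)$ is $(i\varepsilon)^n\int S_n^T\prod_jf_j$. Hence $\nu$ represents $S$.

{\em Mixing.} Let $f,g\in C_c^\infty(\R^d)$, and let $g_v$ be the translate of $g$ by $v$. For large $|v|$,
\[
\cC(f+g_v)=\cC(f)\,\cC(g)\exp R(i\varepsilon\sin f,\,i\varepsilon\sin g_v).
\]
The last exponent tends to zero by (\ref{6.1eqa}) and dominated convergence. The functions $e^{i\phi(f)}$ span a dense subspace of $L^2(\nu')$, so $\nu'$ is mixing.

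{\em Reflection positivity.} Let $f_1,\ldots,f_p\in C_c^\infty(\R^d_+)$ be real and put $F_a=i\varepsilon\sin f_a$. By (\ref{7.1eqa}),
\begin{equation}
\label{7.2eqa}
\cC(f_b-\theta f_a)=\overline{\cC(f_a)}\;\cC(f_b)\,\exp R(\theta\overline{F_a},F_b).
\end{equation}
The exponential formula for partitions gives
\begin{equation}
\label{7.3eqa}
\exp R(\theta\overline{F_a},F_b)=\sum_{j,l\geq0}\frac1{j!\,l!}\int W(X,Y)\prod_{x\in X}\overline{F_a(x)}\prod_{y\in Y}F_b(y)\,dX\,dY ,
\end{equation}
where $X$ has $j$ points and $Y$ has $l$ points. The same formula with absolute values shows that the right hand side converges absolutely.

Restrict (\ref{7.3eqa}) to $j,l\leq n$, and to sets $X$ and $Y$ each of which has all its distances at least $1/n$. There $W$ is continuous, so Lemma \ref{7.1lem} shows that the resulting matrix in $(a,b)$ is positive semidefinite. Let $n\to\infty$. Then (\ref{7.3eqa}), and hence (\ref{7.2eqa}), is positive semidefinite. This is reflection positivity for linear combinations of the $e^{i\phi(f)}$ with $f\in C_c^\infty(\R^d_+)$. These are dense among the square integrable functions of the half-space.\prend

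\section{The Wick square in four dimensions}
\label{8sec}
Let $\varphi$ be the free scalar field of mass $m>0$, and let $C=(-\Delta+m^2)^{-1}$. Its Wick square $\Phi={:}\varphi^2{:}$ is a Wightman field in every dimension. It has $S_1=0$ and, for $n\geq2$,
\[
S_n^T(x)=\frac{2^{n-1}}n\sum_{\pi\in{\rm Perm}(n)}\prod_{j=1}^nC(x_{\pi(j)}-x_{\pi(j+1)}),\qquad\pi(n+1)=\pi(1).
\]
For $d=4$ the function $S_2^T=2C^2$ is not locally integrable. This is why the Euclidean Wick square does not exist as a random distribution there. However, $|x|^2C(x)^2$ is integrable for $d<6$. For $n\geq3$ and $d<6$ we also have
\[
\int S_n^T(0,x_2,\ldots,x_n)\,dx_2\cdots dx_n=2^{n-1}(n-1)!\int\frac{dp}{(2\pi)^d\,(p^2+m^2)^n}\leq A^n\,n! .
\]
So (\ref{6.1eqa}) holds, and F1 gives conditions 1--3. Theorem \ref{7.1theo} yields:

\begin{cor}
\label{8.1cor}
For $d=4$ and $d=5$ there is a Euclidean invariant, reflection positive and mixing probability measure on $\cS'(\R^d)$, with exponential moments near zero, that represents the Wightman field ${:}\varphi^2{:}$. Its truncated moments of all orders $n\geq2$ are strictly positive at non-coinciding points. In particular, the field reconstructed from it is not a generalized free field.
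\end{cor}

\begin{rem}
\label{8.1rem}{\rm
Non-Gaussian reflection positive measures are easy to obtain if one adds an independent Poisson white noise to a free field, or takes a mixture of free fields. The first example is Gaussian at separated points, and the second is not mixing. Corollary \ref{8.1cor} has neither defect.

The corollary does not conflict with the triviality theorem \cite{AD}, which concerns scaling limits of the spin field in Ising and $\phi^4$ models. It shows that Euclidean invariance, reflection positivity, mixing and exponential moments do not by themselves force Gaussian behaviour in $d=4$. It also shows that a non-Gaussian measure with these properties need not describe an interaction.}
\end{rem}

\begin{rem}
\label{8.2rem}{\rm
The moments in Corollary \ref{8.1cor} obey $|\langle\prod_j\phi(f_j)\rangle_\nu|\leq c\,n!\prod_j\|f_j\|_*$, which is a growth condition of the kind required in \cite{OS}. They do not obey the regularity axiom in the form of \cite{GJ}, which asks for a locally integrable two-point function. No measure representing ${:}\varphi^2{:}$ in $d=4$ can do so.

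We leave open Problem P2 for general massive Wightman fields, and in particular for the Wick square in $d\geq6$. There the renormalization needs more than two derivatives, and the factor $(n')^{n'/2}$ in Lemma \ref{5.2lem} is no longer compensated by the exponential series.}
\end{rem}

\appendix

\section{Positivity of a polymer partition function}
\label{Asec}
The following argument is the classical induction of Gruber and Kunz \cite{GK} and Dobrushin \cite{Do}. We use the notation of Section \ref{6sec}, with the variables $u_Q$ fixed.

\begin{lem}
\label{A.1lem}
Suppose that the real number $a_Q$ depends only on the signed points in $Q$, equals 1 if there are none, and obeys $|a_Q|\leq C_1^{n_Q}$. Suppose also that for every cube $Q$
\begin{equation}
\label{A.1eqa}
\int_{\gamma\ {\rm touches}\ Q}(4C_1)^{n(\gamma)}\,|\rho|(d\gamma)\leq\log2 .
\end{equation}
Then $Z(\Lambda)>0$.
\end{lem}
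\noindent{\bf Proof.} Two clusters are called linked if they touch a common cube. Put $\bar\rho=(2C_1)^{n(\gamma)}|\rho|$ and $b_0=0$, and let
\[
b_p=\sup_Q\sum_{j=1}^p\frac1{j!}\,\bar\rho^{\otimes j}\{\mbox{connected families that touch }Q\}.
\]
From such a family remove the clusters that touch $Q$. Each remaining component touches a cube containing a point of a removed cluster, and different components touch different cubes. So the family can be encoded by the removed clusters, each point of which carries either nothing or one connected family touching its cube. Therefore
\[
1+b_p\leq\sup_Q\exp\int_{\gamma\ {\rm touches}\ Q}(1+b_{p-1})^{n(\gamma)}\,\bar\rho(d\gamma).
\]
By (\ref{A.1eqa}) and induction, $b_p\leq1$ for all $p$.

For $X\subseteq\Lambda$, let $w(X)$ be the contribution to $Z(\Lambda)$ of the connected families that touch exactly the cubes of $X$. We have just shown that $\sum_{X\ni Q}2^{|X|}|w(X)|\leq1$. For $\Lambda'\subseteq\Lambda$, let $Z(\Lambda')$ be the sum restricted to clusters in $\Lambda'$. Splitting off the component that touches $Q\in\Lambda'$ gives
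\[
Z(\Lambda')=Z(\Lambda'\setminus\{Q\})+\sum_{Q\in X\subseteq\Lambda'}w(X)\,Z(\Lambda'\setminus X).
\]
We claim that $Z(\Lambda')\geq\frac12Z(\Lambda'\setminus\{Q\})>0$ for all $Q\in\Lambda'$, starting from $Z(\emptyset)=1$. If this holds for smaller sets, then $0<Z(\Lambda'\setminus X)\leq2^{|X|-1}Z(\Lambda'\setminus\{Q\})$. So the last sum is at most $\frac12Z(\Lambda'\setminus\{Q\})$ in absolute value, which proves the claim.\prend

\section{A Sobolev inequality with one boundary point}
\label{Bsec}
\begin{lem}
\label{B.1lem}
Let $B$ be the ball of radius $\varrho\leq1$ around $x$, let $y\in\partial B$, and let $w\in C^q(\bar B)$ with $q=2d+2$. Then
\[
|J_1w(x)|\leq C\,|J_qw(y)|+C\int_B|J_qw|,
\]
where $C$ depends only on $d$. If $\varrho=1$, the first term on the right can be omitted.
\end{lem}
\noindent{\bf Proof.} The embedding of $W^{d+1,1}$ into the continuous functions on the unit ball \cite{AF} gives, after scaling,
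\[
\sup_B|g|\leq C\varrho^{-d}\int_B|J_{d+1}g| .
\]
For $\varrho=1$, apply this to $g=\partial^\alpha w$ with $|\alpha|\leq1$. In general, Taylor's formula at $y$ gives
\[
|\partial^\alpha w(x)|\leq C\,|J_dw(y)|+C\varrho^d\sup_B|\nabla^d\partial^\alpha w| .
\]
Now apply the first inequality to $g=\nabla^d\partial^\alpha w$. The powers of $\varrho$ cancel, and at most $2d+2$ derivatives of $w$ occur.\prend

\begin{thebibliography}{99}
\small
\bibitem{AF} R. A. Adams, J. J. F. Fournier, {\em Sobolev Spaces}, 2nd ed., Academic Press, 2003.
\bibitem{AD} M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, Ann. of Math. {\bf 194} (2021), 163--235.
\bibitem{AGW1} S. Albeverio, H. Gottschalk, J.-L. Wu, Convoluted generalized white noise, Schwinger functions and their analytic continuation to Wightman functions, Rev. Math. Phys. {\bf 8} (1996), 763--817.
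\bibitem{AGW2} S. Albeverio, H. Gottschalk, J.-L. Wu, Models of local relativistic quantum fields with indefinite metric (in all dimensions), Commun. Math. Phys. {\bf 184} (1997), 509--531.
\bibitem{AKYY} S. Albeverio, S. Kawasaki, Y. Yahagi, M. W. Yoshida, Direct construction of scalar quantum fields by L\'evy fields, arXiv:2604.20359.
\bibitem{BY} H.-J. Borchers, J. Yngvason, Necessary and sufficient conditions for integral representations of Wightman functionals at Schwinger points, Commun. Math. Phys. {\bf 47} (1976), 197--213.
\bibitem{DGO} S. H. Djah, H. Gottschalk, H. Ouerdiane, Feynman graph representation of the perturbation series for general functional measures, J. Funct. Anal. {\bf 227} (2005), 153--187.
\bibitem{Do} R. L. Dobrushin, Estimates of semi-invariants for the Ising model at low temperatures, Amer. Math. Soc. Transl. Ser. 2 {\bf 177} (1996), 59--81.
\bibitem{FH} K. Fredenhagen, J. Hertel, Local algebras of observables and pointlike localized fields, Commun. Math. Phys. {\bf 80} (1981), 555--561.
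\bibitem{GJ} J. Glimm, A. Jaffe, {\em Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.
\bibitem{GK} C. Gruber, H. Kunz, General properties of polymer systems, Commun. Math. Phys. {\bf 22} (1971), 133--161.
\bibitem{KLS} T. Kuna, J. L. Lebowitz, E. R. Speer, Realizability of point processes, J. Stat. Phys. {\bf 129} (2007), 417--439.
\bibitem{LP} G. Last, M. Penrose, {\em Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{LJ} Y. Le Jan, Reflection positivity of discrete and Brownian loop-soup occupation fields, arXiv:2611.32453.
\bibitem{LPS} A. Lindner, L. Pan, K. Sato, On quasi-infinitely divisible distributions, Trans. Amer. Math. Soc. {\bf 370} (2018), 8483--8520.
\bibitem{Lu} E. Lukacs, {\em Characteristic Functions}, 2nd ed., Griffin, 1970.
\bibitem{Ne} E. Nelson, Construction of quantum fields from Markoff fields, J. Funct. Anal. {\bf 12} (1973), 97--112.
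\bibitem{OS} K. Osterwalder, R. Schrader, Axioms for Euclidean Green's functions I, II, Commun. Math. Phys. {\bf 31} (1973), 83--112; {\bf 42} (1975), 281--305.
\bibitem{Si} B. Simon, {\em The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.
\bibitem{Yn} J. Yngvason, Euclidean invariant integral representations for Schwinger functionals, J. Math. Phys. {\bf 27} (1986), 311--320.
\end{thebibliography}
\end{document}
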